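\documentclass{amsart}
\usepackage{a4wide,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Hor}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}_{\lambda,\Lambda}}
\newcommand{\Sol}{\mathcal{S}_{\lambda,\Lambda}}
\newcommand{\Mp}{\mathcal{M}^+_{\lambda,\Lambda}}
\newcommand{\Mm}{\mathcal{M}^-_{\lambda,\Lambda}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Liouville theorems on Lie groups]{Liouville theorems for fully nonlinear subelliptic equations: a classification of the Lie groups on $\R^d$}
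\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 35B53, 35J70, 35J60; Secondary: 35H20, 22E25, 60J60.}
\keywords{Fully nonlinear equation, H\"ormander condition, Liouville theorems, Pucci operators, solvable Lie group, Heintze group.}

\begin{abstract}
We determine on which Lie groups $(\R^d,\circ)$ the Liouville theorem holds for fully nonlinear uniformly subelliptic equations built on left-invariant H\"ormander vector fields. Bounded solutions are constant, for all ellipticity constants, if and only if the group is nilpotent or carries a left-invariant metric of negative curvature. Solutions bounded from one side are constant if and only if the group is nilpotent. On a solvable group, the Liouville property for mere supersolutions of Pucci's minimal operator holds for some ellipticity ratio if and only if the volume growth is polynomial. These answers do not depend on the choice of the vector fields, and they differ from those known for sub-Laplacians. For instance, the property for bounded solutions holds on $\R$ and on the affine group of the line, and fails on their product.
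\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the Liouville property for viscosity solutions of the degenerate elliptic equation
\begin{equation}\label{eq}
F(x,(D^2_\X u)^*)=0\quad\text{in }\R^d .
\end{equation}
Here $\X=(X_1,\dots,X_m)$ is a family of vector fields and $(D_\X^2u)^*$ is the symmetric part of the matrix $(X_iX_ju)$. We assume that the fields are linearly independent, satisfy the H\"ormander condition, and are left-invariant on a Lie group $G=(\R^d,\circ)$. No dilations are required. Of the operator we only ask that
\[
\Mm(M)\le F(x,M)\le\Mp(M),
\]
where $\Mm(M)$ and $\Mp(M)$ are the minimum and the maximum of $\mathrm{Tr}(-AM)$ over the set $\A$ of symmetric matrices with $\lambda I\le A\le\Lambda I$, and $0<\lambda\le\Lambda$. Continuous solutions of all these equations belong to the class $\Sol$ of functions $u\in C(G)$ such that
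\[
\Mm((D^2_\X u)^*)\le0\le\Mp((D^2_\X u)^*)\quad\text{in }G
\]
in the viscosity sense.

\smallskip
We first review what is known. For the Euclidean fields, the Krylov--Safonov inequality shows that a function in $\Sol$ bounded from one side is constant \cite{CC}. In the Heisenberg group a scale-invariant Harnack inequality was obtained under Cordes--Landis restrictions on the ellipticity \cite{GT,AGT}. For supersolutions, Cutr\`i and Leoni \cite{CL} proved that the solutions of
\begin{equation}\label{super}
\Mm((D^2_\X v)^*)\ge0,\qquad v\ge0,
\end{equation}
are constant in the Euclidean case if $d\le\Lambda/\lambda+1$. Cutr\`i and Tchou \cite{CT} treated the Heisenberg group, where the homogeneous dimension replaces $d$. Bardi and Goffi \cite{BG1,BG2}, building on \cite{BC}, gave sufficient conditions for general H\"ormander fields in terms of Lyapunov functions. They verified them, by computations with a homogeneous norm, on the Heisenberg group, on some other Carnot groups and in Grushin geometries. These works leave open in which geometries the Liouville theorems hold.

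For the sub-Laplacian $\Delta=\sum X_i^2$ the corresponding question has classical answers. Bounded harmonic functions are constant exactly when $G$ is amenable, which for our groups means solvable \cite{Az,Ra}. Positive ones are constant exactly when $G$ has polynomial volume growth \cite{Gu,VSC,BE}. See also \cite{BSW} for the group Sol, and \cite{BF} for a recent classification concerning all random walks with a left-invariant law.

\smallskip
We answer the question for equation \eqref{eq}. Let $\g$ be the Lie algebra of $G$ and $\n=[\g,\g]$. One calls $G$ a \emph{Heintze group} if it is solvable, $\n$ has codimension one, and for some $Z\in\g$ all eigenvalues of $\ad Z$ on $\n$ have positive real part. For $d\ge2$ these are exactly the groups with a left-invariant Riemannian metric of negative sectional curvature \cite{He}. We call \emph{admissible} a linear operator
\[
L=\sum_{i,j} a_{ij}(x)X_iX_j
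\]
whose matrix $a$ is smooth and takes values in some $\A$.

\begin{thm}\label{main1}
For every group $G=(\R^d,\circ)$ and every family $\X$ as above, the following are equivalent.
\begin{itemize}
\item[(a)] For all $\lambda\le\Lambda$, the bounded functions in $\Sol$ are constant.
\item[(b)] For every admissible $L$, the bounded smooth solutions of $Lu=0$ are constant.
\item[(c)] $G$ is nilpotent or a Heintze group.
\end{itemize}
\end{thm}

\begin{thm}\label{main2}
Fix any $\lambda<\Lambda$. All functions in $\Sol$ that are bounded from one side are constant if and only if $G$ is nilpotent.
\end{thm}

\begin{thm}\label{main3}
Let $G$ be solvable. If its balls of large radius $R$ have volume at most $CR^{Q_\infty}$ and $Q_\infty\le\Lambda/\lambda+1$, then every continuous viscosity solution of \eqref{super} is constant. If $G$ does not have polynomial growth, then \eqref{super} has bounded nonconstant solutions for all $\lambda\le\Lambda$.
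\end{thm}

Thus the nonlinear properties are governed neither by amenability nor, in the case of solutions, by volume growth. The main work is the implication (b)$\Rightarrow$(c). We construct coefficients for which the associated diffusion remembers forever one bit of information, although its image in the abelianization of $G$ is a martingale. If $G$ contains a rotation, the bit is the sign of a drift. Otherwise we write it in the digits of a coordinate, in the spirit of the singular elliptic measures of Modica and Mortola \cite{MM}. Such a record is erased again and again, so it must be kept in two places which are never erased together. Among the groups of exponential growth, the Heintze groups are those with no second place. The idea of hiding a bias in an exponentially branching geometry goes back to T.~Lyons \cite{Ly}, who proved that the Liouville property for Laplace--Beltrami operators is not invariant under quasi-isometries.

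For the positive results we need, as a tool, a local Harnack inequality with no restriction on $\Lambda/\lambda$, and we include a proof. Its starting point is to control the entropy of an adjoint solution by the dissipation of a bounded quadratic functional. This idea appears for kinetic equations in \cite{LMMNSZ,HZ}. There the regularized density solves a local equation; here it does not, and we use kernel estimates instead.

\smallskip
The plan is the following. Section \ref{glimpse} explains the method for the counterexamples in its simplest instance. Section \ref{general} proves the Harnack inequality on a general Lie group, and Section \ref{positive} contains the Liouville theorems. Section \ref{roots} describes the remaining solvable groups, and Section \ref{bounded} constructs bounded solutions on them. In Section \ref{final} we conclude the proofs and discuss examples and sharpness.

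\section{A first look at the method: rotating vector fields}\label{glimpse}

We fix some notation. The identity of $G$ is $e$, and $\Hor\subset\g$ is the span of $\X$. From now on $Du=(X_iu)$ and $D^2u=(X_iX_ju)$, and we write $a(Du,Dv)=\sum a_{ij}X_iu\,X_jv$. For a constant matrix $A$ we set $L_A=\sum A_{ij}X_iX_j$. A homomorphism $z$ of $G$ into $\R$ or $\C$ is identified with its differential. Thus $Xz=z(X)$ is constant for $X\in\g$, and $D^2z=0$. By the H\"ormander condition, a function annihilated by $\Hor$ is constant. An admissible operator is hypoelliptic and generates a non-explosive diffusion $x_t$.

The next lemma is a variant of the criterion of two disjoint massive sets \cite{Gr}.

\begin{lemma}\label{crit}
Let $L^+$, $L^-$ be admissible with coefficients in $\A$, and let $E^+$, $E^-$ be disjoint closed sets. Assume that the diffusion of $L^\pm$ started at $e$ lies in $E^\pm$ for all large times, almost surely. Then some admissible $L$ with coefficients in $\A$ has a bounded nonconstant smooth solution of $Lu=0$.
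\end{lemma}

\begin{proof}
Let $L$ be a smooth convex combination of $L^+$ and $L^-$ which equals $L^\pm$ near $E^\pm$. By the Markov property there are points $x^\pm$ from which the diffusion of $L^\pm$ never leaves $E^\pm$ with probability greater than $1/2$. The same is then true for the diffusion of $L$. Let $u(x)$ be the probability that the latter, started at $x$, lies in $E^+$ for all large times. Then $u$ has the mean value property, so it is a smooth solution, and $u(x^-)<1/2<u(x^+)$.
\end{proof}

\begin{prop}\label{rot}
Suppose that there are a homomorphism $\varphi:G\to\R$, a linear map $\alpha:\g\to\C$ and a smooth function $\xi$ with $X\xi=e^{i\varphi}\alpha(X)$ for all $X\in\g$. Suppose also that $\varphi(Z)=\alpha(Y)=1$ and $\varphi(Y)=\alpha(Z)=0$ for some $Z,Y\in\Hor$. Then for all $\lambda<\Lambda$ some admissible operator with coefficients in $\A$ has a bounded nonconstant solution.
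\end{prop}

\begin{proof}
We may assume $\lambda<1<\Lambda$. For small $\eps>0$ set $L^\pm=\Delta\mp\eps\sin\varphi\,(ZY+YZ)$. We have $(ZY+YZ)\xi=ie^{i\varphi}$, and $\Delta\xi=qe^{i\varphi}$ for a constant $q$. Hence
\[
L^\pm\re\xi=\re(qe^{i\varphi})\pm\eps\sin^2\varphi,\qquad L^\pm f(\varphi)=|D\varphi|^2f''(\varphi)
\]
for every smooth $f$. So there are periodic functions $f^\pm$ with $L^\pm(\re\xi+f^\pm(\varphi))=\pm\eps/2$. Since $D\xi$ and $D\varphi$ are bounded, the law of large numbers for martingales gives $\re\xi(x_t)/t\to\pm\eps/2$. Apply Lemma \ref{crit} with $E^\pm=\{\pm\re\xi\ge1\}$.
\end{proof}

\begin{ex}\label{rt}
The roto-translation fields $Z=\partial_3$, $Y=\cos x_3\,\partial_1+\sin x_3\,\partial_2$ on $\R^3$ satisfy the assumptions with $\varphi=x_3$ and $\xi=x_1+ix_2$.
\end{ex}

\section{The general case: a local Harnack inequality}\label{general}

In this section $G$ is any connected Lie group, and constants depend on $G$, $\X$, $\lambda$, $\Lambda$.

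\begin{thm}\label{harnack}
For every compact set $K\subset G$ there is $C$ such that $C^{-1}u(x)\le u(xk)\le Cu(x)$ for all $x\in G$, $k\in K$, and all nonnegative $u\in\Sol$.
\end{thm}

Let $B_r(x)$ be the balls of the Carnot--Carath\'eodory distance and $B_r=B_r(e)$. The symbol $|E|$ denotes a left Haar measure, so that $|B_r(x)|\simeq r^Q$ for $r\le10$, where $Q$ is the local dimension. Integrals are taken with respect to a right Haar measure, for which the $X_i$ are skew-adjoint. The two measures are comparable on $B_2$.

\subsection{Heat and Poisson semigroups}

Let $H_t^A=e^{tL_A}$ and $H_t=e^{t\Delta}$. These are symmetric Markov semigroups and preserve integrals. For integral operators we write $S\preceq T$ if $|Sf|\le C\,T|f|$ for all $f$. We denote by $X^I$ a product of $|I|$ of the fields $X_i$.

We use the Gaussian bounds for small times \cite{VSC}, see also \cite[Lemma 3.1]{BPV}. If $\delta_G$ is the modular function and $|x|=\dist(e,x)$, the convolution kernels satisfy, for $t$ in a bounded interval,
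\[
|X^Ih^A_t|\le C\delta_G^{1/2}\,t^{-(Q+|I|)/2}e^{-c|x|^2/t},\qquad h_t\ge c\,\delta_G^{1/2}\,t^{-Q/2}e^{-C|x|^2/t}.
\]
Indeed, $L_A$ is the sub-Laplacian of another basis of $\Hor$. The upper bound is uniform for $A\in\A$. It is derived from Davies' weighted $L^2$ estimate and from the interior estimates for $\partial_t-L_A$ at small scales, and both are uniform in $A$; see \cite{BBLU} for this uniformity in the case of general H\"ormander fields. Splitting $H^A_t=H^A_{t/2}H^A_{t/2}$ and using symmetry, we get for bounded $t$, $|I|$, $|J|$
\begin{equation}\label{gauss}
X^IH^A_tX^J\preceq t^{-(|I|+|J|)/2}H_{\kappa t}.
\end{equation}
This holds also with $H_t$ in place of $H^A_t$, and for any sufficiently large constant $\kappa$. We will increase $\kappa$ when needed.

\begin{lemma}\label{mixed}
For $0<s,t\le1$, $A\in\A$ and $|J|\le4$,
\[
X_iH_tH_s^AX^J\preceq(t+s)^{-(1+|J|)/2}H_{\kappa(t+s)},\qquad
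\Delta H_tH_s^AX^J\preceq(t+s)^{-(2+|J|)/2}H_{\kappa(t+s)} .
\]
\end{lemma}

\begin{proof}
If $t\le s$, write $\Delta H_t=H_t\Delta$ and $X_iH_t=X_i+\int_0^tX_iH_\tau\Delta\,d\tau$. Then apply \eqref{gauss} to $X_iH_s^AX^J$, $\Delta H^A_sX^J$ and $X_iH_\tau$. If $s\le t$, use Taylor's formula
\[
H_s^A=\sum_{k=0}^2\frac{(-t)^k}{k!}L_A^kH^A_{s+t}-\frac12\int_s^{s+t}(\tau-s)^2L_A^3H_\tau^A\,d\tau .
\]
Apply \eqref{gauss} separately to $X^IH_tL_A^k$ and to $H^A_\tau X^J$, and note that $\int_s^{s+t}(\tau-s)^2\tau^{-|J|/2}d\tau\le Ct^{3-|J|/2}$.
\end{proof}

The Poisson semigroup is
\[
P_r=\int_0^\infty\eta_r(t)H_t\,dt,\qquad \eta_r(t)=(4\pi)^{-1/2}\,r\,t^{-3/2}e^{-r^2/4t},
\]
and it satisfies $\partial_r^2P_r=-\Delta P_r$. From the formula for $\eta_r$ we get, for $\kappa\ge2$ and fixed $j$,
\begin{equation}\label{poisson}
P_r\le2P_{r'}\quad\text{if }\tfrac r2\le r'\le r,\qquad \int_0^\infty(1+r^2/t)^j\,\eta_r(t)H_{\kappa t}\,dt\preceq P_r .
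\end{equation}
Set $\nabla=(X_1,\dots,X_m,\partial_r)$. For $r\le1$ we have
\begin{equation}\label{grad}
r\nabla P_r\preceq P_r .
\end{equation}
To see this, note that $r\partial_r\eta_r=(1-r^2/2t)\eta_r$. For $t\le r^2$ use \eqref{gauss} and \eqref{poisson}. For $t\ge r^2$ use $rX_iH_t\preceq H_{t+(\kappa-1)r^2}$ and $\eta_r(t)\le C\eta_r(t+(\kappa-1)r^2)$.

\subsection{An entropy estimate}

\begin{prop}\label{entropy}
Let $\mu\ge0$ and the symmetric matrix $M$ be smooth and supported in $B_2$, with $\lambda\mu I\le M\le\Lambda\mu I$. Put $f=\sum X_iX_jM_{ij}$. If $R\le1$ and $\|\mu\|_1+R^2\|f\|_1\le1$, then
\[
\int\mu\log(1+R^Q\mu)\le C .
\]
\end{prop}

\begin{proof}
\emph{Step 1: a bounded monotone quantity.} We may assume $\mu\not\equiv0$. Set
\[
u_r=P_r\mu,\qquad A_r=P_rM/u_r\in\A,\qquad \beta(r)=\int|A_r|^2u_r\in[0,m\Lambda^2].
\]
For $\sigma<r$ let $V_{\sigma,r}(x)$ be the value of $P_{r-\sigma}(u_\sigma|A_\sigma-A|^2)(x)$ for the constant matrix $A=A_r(x)$. Expanding the square we find $V_{\sigma,r}=P_{r-\sigma}(u_\sigma|A_\sigma|^2)-|A_r|^2u_r$. Therefore
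\begin{equation}\label{var}
\int V_{\sigma,r}=\beta(\sigma)-\beta(r).
\end{equation}

\emph{Step 2: a representation of $\nabla u_r$.} Let $r\le R$, and let $K_r$ be the vector of operators with components
\[
\int_0^{R^2}\eta_r(t)\,rX_iH_t\,dt\quad(i=1,\dots,m),\qquad \int_0^{R^2}\eta_r(t)\,2t\Delta H_t\,dt .
\]
Then $\|r\nabla u_r-K_r\mu\|_1\le Cr/R$. For the first $m$ components this follows from \eqref{gauss} and $\int_{R^2}^\infty\eta_r\le Cr/R$. For the last one we also integrate by parts on $(0,R^2)$, using $r\partial_r\eta_r=-\partial_t(2t\eta_r)$.

For any $A\in\A$ put $N=M-A\mu$. Then $\mu=H^A_{R^2}\mu-\int_0^{R^2}H_s^AL_A\mu\,ds$ and $L_A\mu=f-\sum X_iX_jN_{ij}$. Hence
\begin{equation}\label{repr}
K_r\mu=K_rH^A_{R^2}\mu-\int_0^{R^2}K_rH_s^Af\,ds+\sum_{i,j}T_{ij}N_{ij},\qquad T_{ij}=\int_0^{R^2}K_rH_s^AX_iX_j\,ds .
\end{equation}
By Lemma \ref{mixed}, $K_rH_s^A$ is dominated by a positive operator, independent of $A$, whose norm on $L^1$ is at most
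\[
Cs^{-1/2}\int_0^{R^2}\eta_r(t)(r+\sqrt t)\,dt\le Cs^{-1/2}\,r\,(1+\log(R/r)).
\]
So the first two terms in \eqref{repr} are dominated by a function independent of $A$, with integral at most $C(r/R)^{1/2}$.

By Lemma \ref{mixed} again, $T_{ij}\preceq\int k(\tau)H_{\kappa\tau}d\tau$ and $T_{ij}\Delta\preceq\int\tau^{-1}k(\tau)H_{\kappa\tau}d\tau$, where
\[
k(\tau)=\int_0^\tau\eta_r(t)\,(r\tau^{-3/2}+t\tau^{-2})\,dt\le C\eta_r(\tau).
\]
Thus \eqref{poisson} gives $T_{ij}\preceq P_r$ and $T_{ij}\Delta\preceq r^{-2}P_r$. We insert the identity
\[
N=2P_{r/4}N-P_{r/2}N-\int_0^{r/2}\min(\sigma,\tfrac r2-\sigma)\,\Delta P_\sigma N\,d\sigma .
\]
Let $\nu$ be the measure $\delta_{1/4}+\delta_{1/2}+\theta\,d\theta$ on $(0,1/2]$. Since $P_\sigma N=u_\sigma(A_\sigma-A)$, we obtain from \eqref{poisson}
\[
|T_{ij}N_{ij}|\le C\int P_{r-\theta r}\big(u_{\theta r}|A_{\theta r}-A|\big)\,\nu(d\theta).
\]
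At each point $x$ we now choose $A=A_r(x)$. The Cauchy--Schwarz inequality yields
\[
r|\nabla u_r|\le C\int(u_rV_{\theta r,r})^{1/2}\,\nu(d\theta)+\rho_r,\qquad \|\rho_r\|_1\le C(r/R)^{1/2}.
\]

\emph{Step 3: integration over the scales.} Since also $r|\nabla u_r|\le Cu_r$ by \eqref{grad}, we get
\[
r^2|\nabla u_r|^2/u_r\le C\int V_{\theta r,r}\,\nu(d\theta)+C\rho_r .
\]
Moreover $\int_0^R(\beta(\theta r)-\beta(r))\,dr/r\le m\Lambda^2\log(1/\theta)$, which is $\nu$-integrable. So \eqref{var} gives
\begin{equation}\label{fisher}
\int_0^Rr\int\frac{|\nabla u_r|^2}{u_r}\,dr\le C .
\end{equation}
Let $c=R^{-Q}$, $\Phi(u)=(u+c)\log(1+u/c)-u$ and $E(r)=\int\Phi(u_r)$. Then $E''(r)=\int|\nabla u_r|^2/(u_r+c)$. The Gaussian bound gives $\|H_t\mu\|_\infty\le C\min(t,1)^{-Q/2}$, whence $u_R\le Cc$. Together with \eqref{grad} this shows that $E(R)+R|E'(R)|\le C$. Finally
\[
E(0)=E(R)-RE'(R)+\int_0^RrE''(r)\,dr\le C
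\]
by \eqref{fisher}, and $\mu\log(1+\mu/c)\le\Phi(\mu)+\mu$.
\end{proof}

\subsection{Proof of the Harnack inequality}

We follow the usual scheme of critical density, double ball and covering, as in \cite{CC,DGL}. In this subsection and in Section \ref{heintze}, \emph{supersolution} refers to $\Mp((D^2v)^*)\ge0$. This means that $\min_AL_A\phi\le0$ at each point where a smooth $\phi$ touches $v$ from below.

Take a basis $Y_j$ of $\g$ adapted to the filtration by bracket length, with weights $q_j$, and put $\Phi_r(y)=\exp(\sum r^{q_j}y_jY_j)$. As $r\to0$, the pullbacks of the fields $rX_i$ by $\Phi_r$ converge smoothly to the generators of a Carnot group. The image of the unit cube contains $B_{r/C}$ and is contained in $B_{Cr}$ \cite{NSW,VSC}. In particular, for $R$ smaller than some $R_0\le1$, there is a smooth $\phi$ supported in $B_{R/2}$ with $0\le\phi\le1=\phi(e)$ and $|L_A\phi|\le C_0R^{-2}$.

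\begin{lemma}\label{density}
For each $\theta\in(0,1)$ there is $\delta>0$ with the following property. If $R\le R_0$, $v\ge0$ is a continuous supersolution in $B_R(x)$, and $|\{v<1\}\cap B_R(x)|\le\delta R^Q$, then $v(x)\ge\theta$.
\end{lemma}

\begin{proof}
Let $x=e$, $\theta<\theta'<1$ and $\eps=(\theta'-\theta)/2C_0$. We may assume that the compact set $K=\{v\le\theta'\}\cap\overline B_{R/2}$ is not empty. We claim that for small $\delta$ there is $w\in C_c^\infty(G)$ with $|w|\le\eps$ and $L_Aw<-R^{-2}$ on $K$ for all $A\in\A$.

Otherwise the minimax theorem gives a probability measure $\pi$ on $K\times\A$ such that
\[
\Big|\int L_Aw(x)\,\pi(dx,dA)\Big|\le\eps^{-1}R^{-2}\|w\|_\infty\quad\text{for all }w\in C_c^\infty(G).
\]
This inequality survives if we average the left translates of $\pi$ against a smooth probability density concentrated near $e$. After doing so, the measures $\pi(dx,\A)$ and $\int_{\A} A\,\pi(dx,dA)$ have smooth densities $\mu$ and $M$. They are supported in a set of measure at most $2\delta R^Q$, and $\int\mu=1$, $R^2\|\sum X_iX_jM_{ij}\|_1\le1/\eps$. Proposition \ref{entropy} bounds $\int\mu\log(1+R^Q\mu)$ by a constant depending on $\eps$. By Jensen's inequality this integral is at least $\log(c/\delta)$, which proves the claim.

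The function $\psi=\theta'\phi-C_0(w+\eps)$ satisfies $\psi\le\theta'$ everywhere, $\psi\le0$ outside $B_{R/2}$, and $L_A\psi>0$ on $K$ for all $A$. A negative minimum of $v-\psi$ on $\overline B_{R/2}$ would be attained at a point of $K\cap B_{R/2}$, which is impossible. Hence $v(e)\ge\psi(e)\ge\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{harnack}]
Let $v\ge0$ denote a continuous supersolution in all of $G$. After decreasing $R_0$, there is $c>0$ such that $v\ge1$ on $B_r(x)$, with $r\le R_0$, implies $v\ge c$ on $B_{10r}(x)$. If not, we would find counterexamples $v_n$ with $x=e$, $r_n\to0$ and $c_n\to0$. The lower relaxed limit of $\min(v_n,1)\circ\Phi_{r_n}$ would be a nonnegative supersolution on the limit Carnot group, equal to $1$ near the origin and to $0$ at some point. This contradicts the strong minimum principle \cite{BG0}. Combining this fact with Lemma \ref{density}, we find $\delta_1,c_1\in(0,1)$ such that for $r\le R_0$ and $t>0$
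\begin{equation}\label{growth}
|\{v\le t\}\cap B_r(x)|\le\delta_1r^Q\quad\Longrightarrow\quad v>c_1t\ \text{ on }B_{5r}(x).
\end{equation}

Assume $v(e)\le1$. Let $B=B_{R_0}$ and $E_k=\{v>c_1^{-k}\}\cap B$ for $k\ge0$. For $x\in E_{k+1}$ let $r$ be the distance from $x$ to $\{v\le c_1^{-k}\}\cap\overline B$, a set which contains $e$. Then $B_r(x)\cap B\subset E_k$. This set contains a ball $B'$ of radius $r/2$, centered on a geodesic from $x$ to $e$. By \eqref{growth}, applied in $B'$ with $t=c_1^{-k-1}$, we have $|B'\setminus E_{k+1}|\ge cr^Q$. Vitali's lemma gives $|E_{k+1}|\le C|E_k\setminus E_{k+1}|$. Therefore, for some $\epsilon>0$,
\begin{equation}\label{weak}
|\{v>t\}\cap B|\le Ct^{-\epsilon}\quad\text{for all }t>0 .
\end{equation}

Now let $0\le u\in\Sol$ with $u(e)\le1$, $u\not\equiv0$ in $B$, and put $\gamma=Q/\epsilon$. Let $x_0$ maximize $(R_0-|x|)^\gamma u(x)$ on $\overline B$. Put $2r=R_0-|x_0|$ and $u_0=u(x_0)$, so that $u\le2^\gamma u_0$ on $B_r(x_0)$. The supersolution $(2^\gamma u_0-u)/((2^\gamma-\frac12)u_0)$ is nonnegative in this ball, and its value at $x_0$ is a fixed number less than $1$. So Lemma \ref{density} gives $|\{u>u_0/2\}\cap B_r(x_0)|\ge\delta r^Q$. By \eqref{weak} we get $r^\gamma u_0\le C$, and hence $u\le C$ on $B_{R_0/2}$. The theorem follows by homogeneity, left translations and a chain of balls.
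\end{proof}

\section{Groups with the Liouville property}\label{positive}

\subsection{Nilpotent groups}

\begin{prop}\label{nil}
If $G$ is nilpotent, every $u\in\Sol$ bounded from one side is constant.
\end{prop}

\begin{proof}
Let $\tilde G$ be the free nilpotent group with $m$ generators and the same step as $G$. Let $\pi:\tilde G\to G$ be the homomorphism sending the generators to the $X_i$. Then $u\circ\pi$ belongs to the class $\Sol$ of $\tilde G$. Indeed, let $\tilde\phi$ touch $u\circ\pi$ from above. After adding a small quadratic term, $\tilde\phi$ has a nondegenerate minimum along the fibre at the contact point. Its local minimum along the fibres is then a smooth function $\phi$ touching $u$ from above, and $\phi\circ\pi\le\tilde\phi$ with equality at the contact point. This gives the subsolution inequality, and the other one is symmetric.

The dilations of $\tilde G$ preserve $\Sol$. So Theorem \ref{harnack} gives $\sup v\le C\inf v$ for every nonnegative $v$ in this class. Take $v=u\circ\pi-\inf u$ or $v=\sup u-u\circ\pi$.
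\end{proof}

\subsection{Heintze groups}\label{heintze}

\begin{prop}\label{hei}
If $G$ is a Heintze group, every bounded $u\in\Sol$ is constant.
\end{prop}

\begin{proof}
Let $a_s=\exp(sZ)$ and $N=\exp\n$. Each point is uniquely of the form $x=a_zn$ with $n\in N$, and $z=z(x)$ is a homomorphism. Choose $\gamma>0$ such that $\|\Ad(a_{-s})|_\n\|\le Ce^{-\gamma s}$ for $s\ge0$. There is a proper function $\rho$ on $N$, smooth and positive off $e$, with $\rho(a_sna_{-s})=e^s\rho(n)$. Let $\psi>0$ be smooth on $N$ and equal to $\rho^\gamma$ where $\rho\ge1$. Put $\Psi(a_zn)=e^{\gamma z}\psi(n)$.

We claim that $|Y^2\Psi|\le C|Y|^2e^{\gamma z}$ for $Y\in\g$. Since $\Psi(a_sx)=e^{\gamma s}\Psi(x)$, it suffices to check this at the points $n=a_sn_0a_{-s}$ with $\rho(n_0)=2$ and $s\ge0$. Near them $\Psi$ equals $\Theta(x)=\rho(xa_{-z(x)})^\gamma$, which is invariant under right multiplication by $a_s$. Therefore
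\[
Y^2\Theta(n)=e^{\gamma s}\,(\Ad(a_{-s})Y)^2\,\Theta(n_0).
\]
The claim follows because $\Ad(a_{-s})Y=z(Y)Z+O(e^{-\gamma s}|Y|)$ and $Z^2\Theta=0$.

Since $L_Ae^{\gamma z}\ge ce^{\gamma z}$, for a large $C_1$ and any $\ell$ the function
\[
W_\ell=e^{-\gamma\ell}(\Psi-C_1e^{\gamma z})+C_1
\]
satisfies $L_AW_\ell<0$ for all $A\in\A$. Moreover $W_\ell\ge e^{-\gamma\ell}\Psi$ on $\{z\le\ell\}$, and $W_\ell(a_\ell n)=\psi(n)$.

Let $v\ge0$ be a continuous supersolution. Let $m_\ell$ be the minimum of $v(a_\ell n)$ over the compact set $\{\psi\le2C_1\}$. If $m_\ell>0$ and $\eps>0$, the function $m_\ell(1-W_\ell/2C_1)-\eps(\ell-z)$ is a strict subsolution of every $L_A$. It lies below $v$ on $\{z=\ell\}$ and tends to $-\infty$ at infinity in $\{z\le\ell\}$. Hence it lies below $v$ on $\{z\le\ell\}$. Letting $\eps\to0$ and then $\ell\to\infty$, we get $\limsup m_\ell\le2v(x)$ for every $x$.

For $v=u-\inf u$ this means $m_\ell\to0$, and Theorem \ref{harnack} gives $u(a_\ell)\to\inf u$. For $v=\sup u-u$ we obtain in the same way $u(a_\ell)\to\sup u$.
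\end{proof}

\subsection{Supersolutions on groups of polynomial growth}

The next argument reduces the problem to the well-known parabolicity of the $p$-Laplacian.

\begin{prop}\label{poly}
If $|B_R|\le CR^p$ for $R\ge1$, with $p=\Lambda/\lambda+1$, then every continuous solution of \eqref{super} is constant.
\end{prop}

\begin{proof}
For each $A\in\A$ we have $L_Av\le0$ in the viscosity sense, hence in the sense of distributions \cite{Is}. Averages of left translates of $v$ satisfy the same inequalities, so we may assume that $v$ is smooth. Where $Dv\ne0$ take $A=\lambda I+(\Lambda-\lambda)Dv\otimes Dv/|Dv|^2$. This shows that $\sum X_i(|Dv|^{p-2}X_iv)\le0$. The group is unimodular, and testing with $\zeta^p(1+v)^{1-p}$ gives
\[
\int\zeta^p|D\log(1+v)|^p\le C\int|D\zeta|^p .
\]
For the logarithmic cutoff $\zeta$ between the radii $R$ and $R^2$, the right-hand side is $O((\log R)^{1-p})$. Hence $Dv=0$.
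\end{proof}

\section{Solvable groups and their roots}\label{roots}

In this section and the next $G=(\R^d,\circ)$ is solvable. Then $\n$ is nilpotent, and $\g$ acts on $(\n/[\n,\n])\otimes\C$ by commuting operators. We call \emph{roots} the weights $\chi:\g\to\C$ of this action. They vanish on $\n$, so they are also homomorphisms $G\to\C$. Since $\n$ is generated by any complement of $[\n,\n]$, each eigenvalue of $\ad X$ on $\n$ is a sum of numbers $\chi(X)$.

\begin{lemma}\label{cases}
If $G$ is not nilpotent, it has a nonzero root. If it is also not a Heintze group, at least one of the following holds.
\begin{itemize}
\item[(R)] Some nonzero root is purely imaginary.
\item[(S)] $\dim\g/\n=1$, and the real parts of two roots are nonzero and of opposite sign.
\item[(P)] $\dim\g/\n\ge2$, and some root has nonzero real part.
\end{itemize}
\end{lemma}

\begin{proof}
The first statement is Engel's theorem. If (R) and (P) fail, then $\g=\R Z\oplus\n$ for some $Z$. Now $\n=[Z,\n]+[\n,\n]$, so $0$ is not a root, and $\re\chi(Z)\ne0$ for all roots. If (S) fails too, these numbers have one sign, and $G$ is a Heintze group.
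\end{proof}

\begin{lemma}\label{cocycle}
Let $\chi$ be a root and let $Z\in\Hor$ satisfy $\chi(Z)\ne0$. There are a linear map $\alpha:\g\to\C$ and a smooth function $\xi:G\to\C$ such that
\[
X\xi=e^\chi\alpha(X)\quad\text{for all }X\in\g,\qquad \alpha(Z)=0,\qquad \alpha\not\equiv0\text{ on }\Hor .
\]
\end{lemma}

\begin{proof}
A common eigenvector of the dual action is a nonzero linear map $\alpha_0:\n\to\C$ with $\alpha_0([X,N])=\chi(X)\alpha_0(N)$. Extend it by $\alpha(X)=\alpha_0([Z,X])/\chi(Z)$. The Jacobi identity gives $\alpha([X,X'])=\chi(X)\alpha(X')-\chi(X')\alpha(X)$. This says that the $1$-form $e^\chi\alpha$ is closed, so it has a primitive $\xi$. Since $\xi$ is not constant, $\alpha$ does not vanish on $\Hor$.
\end{proof}

Assume now that $z=\re\chi$ is not zero, and choose $Z\in\Hor$ with $z(Z)=1$. The next lemma produces a smooth substitute $\varrho$ for $\log^+(e^{-z}|\xi|)$. We will see that, along any of our diffusions, $b=z+\varrho$ is close to the running maximum of $z$.

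\begin{lemma}\label{depth}
Given $\lambda\le\Lambda$, there is a smooth function $\varrho\ge1$, equal to $\frac12\log(1+e^{-2z}|\xi|^2)+O(1)$, such that $b=z+\varrho$ satisfies
\begin{equation}\label{b}
|Db|+|D^2b|\le Ce^{-\varrho},\qquad L_Ab=L_A\varrho\ge ce^{-\varrho}\quad\text{for all }A\in\A .
\end{equation}
Moreover $|D\varrho|$ is bounded independently of $\lambda$ and $\Lambda$. For small $\delta\in(0,1)$,
\begin{equation}\label{expb}
L_Ae^{-\delta b}\le-ce^{-\delta b-\varrho},\qquad L_Ae^{\delta b}\le Ce^{\delta z}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\hat\xi=e^{-\chi}\xi$ and $s=\frac12\log(1+|\hat\xi|^2)$. Since $X\hat\xi=\alpha(X)-\chi(X)\hat\xi$, we have
\[
X(s+z)=\frac{\re(\overline{\hat\xi}\,\alpha(X))+z(X)}{1+|\hat\xi|^2}.
\]
It follows that $|D(s+z)|+|D^2s|\le Ce^{-s}$. Where $\hat\xi=0$ we have $L_As\ge\lambda\sum|\alpha(X_i)|^2>0$, so $L_As\ge c$ for small $|\hat\xi|$. Elsewhere $|Ds|\ge c$, because $Zs=-|\hat\xi|^2/(1+|\hat\xi|^2)$.

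Put $\varrho=f(s)$, where $f(0)=1$ and $f'(s)=\exp(-Ne^{-s})$. Then
\[
L_A\varrho=f'(s)\big(L_As+Ne^{-s}A(Ds,Ds)\big)\ge ce^{-s}
\]
if $N$ is large. Since $0\le1-f'\le Ne^{-s}$, the other statements up to \eqref{b} follow, and $|D\varrho|\le|Ds|$. Finally \eqref{expb} is a direct consequence of \eqref{b}.
\end{proof}

\begin{prop}\label{expo}
Suppose that some root has nonzero real part. Then \eqref{super} has a bounded nonconstant solution for all $\lambda\le\Lambda$, and $\Delta u=0$ has a nonnegative nonconstant solution.
\end{prop}

The second statement is known \cite{BE}, but the proof is now short.

\begin{proof}
By \eqref{expb} and concavity, $1-\exp(-e^{-\delta b})$ solves \eqref{super}. Next take $\lambda=\Lambda=1$ and set
\[
\overline u=(\varrho+C_1)e^{-\delta b},\qquad \underline u=\Big(\frac{\varrho}{1+e^{\delta b}}+e^{-\varrho/2}-C_1\Big)^+ .
\]
For large $C_1$, \eqref{b} and \eqref{expb} give $\Delta\overline u\le0$. Where $\underline u>0$ we have $\varrho\ge C_1-1$, and so $\Delta\underline u\ge ce^{-\varrho/2}-C\varrho e^{-\varrho}>0$. Thus $\underline u$ is a Lipschitz subsolution, and $\underline u\le\overline u$. Then $H_t\underline u$ increases to a harmonic function $u$ with $\underline u\le u\le\overline u$. Along $x\exp(-tZ)$, with $\xi(x)\ne0$, the function $b$ stays bounded and $\varrho\to\infty$. Hence $u$ is unbounded.
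\end{proof}

\section{Nonconstant bounded solutions}\label{bounded}

\begin{thm}\label{cex}
In the cases {\upshape(S)} and {\upshape(P)}, some admissible operator has a bounded nonconstant solution.
\end{thm}

We will build operators $L^\pm$ and pairs of nonnegative functions $w_\pm$ with $L^\pm w_\pm\le C$. Then $w_\pm$ grows at most polynomially in time along the diffusion of $L^\pm$. On the other hand, $\max(w_+,w_-)$ will be very large on a whole region, and there the two diffusions cannot meet. One family of such functions covers the region where $\varrho$ is large, and a second family covers the rest.

\subsection{The first record}

Keep $\chi$, $z$, $Z$, $\alpha$, $\xi$ as in Section \ref{roots}, and write $\chi=(1+i\omega)z+i\varphi$ with $\omega=\im\chi(Z)$. Then $\varphi$ is a real homomorphism and $\varphi(Z)=0$. Let $\Hor_0=\Hor\cap\ker z$. The map $\alpha$ does not vanish on $\Hor_0$, and neither does $\varphi$ unless $\varphi\equiv0$. So we can choose $Y\in\Hor_0$ with $\alpha(Y)\ne0$, and with $\varphi(Y)\ne0$ unless $\varphi\equiv0$. Multiplying $\xi$ by a constant, we arrange $\alpha(Y)=1$.

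Given $R$, $T>0$ and $\ell_0\in\R$, put for $k\in\mathbb Z$
\[
\ell_k=\ell_0+kT,\qquad t_k=\ell_k-z,\qquad \theta_k=R\re(e^{-(1+i\omega)\ell_k}\xi).
\]
Dropping the index, we have $Zt=-1$, $Z\theta=Z\varphi=Yt=0$, and
\begin{equation}\label{theta}
Y\theta=Re^{-t}\cos(\varphi-\omega t),\qquad |D\theta|+|D^2\theta|\le CRe^{-t}.
\end{equation}

\begin{lemma}\label{first}
There are $R>0$ and bounded smooth functions $\sigma_\pm(t,\theta,\varphi)\ge0$, supported in $0\le t\le2$, with the following property. For each $P\ge1$ there is $T_1\ge2$ such that, for all large $T$, all small $\eps>0$ and every $\ell_0$, there are $C^2$ functions $w^n_\pm\ge0$, $n\ge1$, with
\begin{equation}\label{w}
w^n_\pm=0\ \text{ on }\{z\ge\ell_n+2\},\qquad \max(w^n_+,w^n_-)\ge c\,e^{c(\ell_n-z)}\ \text{ on }\{z\le\ell_n\}.
\end{equation}
They satisfy $L^\pm w^n_\pm\le C$ for every admissible $L^\pm$ such that $|a|\le P$, $a(Dz,Dz)\ge1/P$, and
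\begin{equation}\label{layer}
L^\pm=Z^2+\sigma_\pm(t_k,\theta_k,\varphi)Y^2+\eps\Delta\quad\text{on each layer }\{0\le t_k\le T_1\}.
\end{equation}
The constants $c$ and $C$ do not depend on $n$.
\end{lemma}

\begin{proof}
\emph{Step 1: a building block.} Fix $\tau\in(0,1]$ with $8|\omega|\tau\le1$. We choose the following functions of one variable.
\begin{itemize}
\item $\psi$ is smooth and convex, $\psi=0$ on $(-\infty,0]$, and $\psi'=1$ on $[\tau,\infty)$.
\item $\eta\in C^2$ vanishes for $t\le-1$, and $\eta''=\frac15\min\{1+t,(1+t)^{-3/2}\}$ for $t\ge-1$. Thus $0\le\eta'\le\frac12$.
\item $\beta(t)=(\psi(t)-\psi(t-\tau))\,\zeta(t/t_*)$, where $t_*\ge2$ is large. Here and below $\zeta$ is a smooth nonincreasing function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.
\end{itemize}
Fix $\epsilon_1>0$ with $\epsilon_1\max\psi''<\min_{[0,2]}\eta''$. By smoothing truncated parabolas we find two more smooth nonnegative functions.
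\begin{itemize}
\item $g$ is $2\pi$-periodic, $g\ge4$ on $[-\frac\pi2,\frac\pi2]$, and $g''<0$ where $g\ge\epsilon_1$.
\item $h$ is $\pi$-periodic, $h(0)=0$, $h(\varphi)\ge\max g$ where $|\cos\varphi|\le\frac12$, and $h''<0$ where $h\ge\epsilon_1$.
\end{itemize}
We use $g_+=g$ for the sign $+$ and $g_-=g(\cdot+\pi)$ for the sign $-$, and omit the sign from the notation. The block is
\[
\phi=\beta(t)h(\varphi)+\psi(t-\tau)g(\theta)-\eta(t).
\]
Note that $Z^2\phi=\beta''h+\psi''(t-\tau)g-\eta''$. For $t\ge2\tau$ we have $Z^2\phi\le-\eta''/2$ if $t_*$ is large, because there $\beta''=O(t_*^{-2})$ is supported in $[t_*,2t_*]$. We claim that, if $R$ is large, $Y^2\phi<0$ at every point where $0\le t\le2\tau$ and $Z^2\phi\ge0$.

If $t\le\tau$, at such a point $\psi''(t)h\ge\eta''$. Then $\psi(t)>0$ and $h>\epsilon_1$. In particular $\varphi\not\equiv0$, and $Y^2\phi=\psi h''\varphi(Y)^2<0$.

If $\tau\le t\le2\tau$, we have $\psi''(t-\tau)(g-h)\ge\eta''$. Then $\psi(t-\tau)\ge c$, $g>\epsilon_1$, and $h<g$. The last inequality gives $|\cos\varphi|>\frac12$, so $|\cos(\varphi-\omega t)|\ge\frac14$. By \eqref{theta},
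\[
Y^2\phi=\beta h''\varphi(Y)^2+\psi(t-\tau)\big(g''(Y\theta)^2+g'Y^2\theta\big)\le C-cR^2+CR<0 .
\]

This proves the claim. Both $Z^2\phi$ and $Y^2\phi$ are functions of $(t,\theta,\varphi)$, periodic in the last two variables; if $\varphi\equiv0$ we only consider the value $\varphi=0$. Let $\sigma$ be a large multiple of a cutoff function of the compact set $\{0\le t\le2\tau,\ Z^2\phi\ge0\}$, supported in $\{0<t<2\tau,\ Y^2\phi<0\}$. Then $(Z^2+\sigma Y^2)\phi\le-c\eta''$ for all $t\ge0$.

\emph{Step 2: each block is a supersolution.} Let $L$ be as in the statement and $\phi_k=\phi(t_k,\theta_k,\varphi)$. We claim that
\begin{equation}\label{block}
L\phi_k\le-c\,\eta''(t_k)\quad\text{in }G .
\end{equation}
For $t_k\le0$ this is clear, since $\phi_k=-\eta(t_k)$. For $t_k\ge2t_*$, \eqref{theta} gives $L\phi_k\le CP(1+t_k)e^{-t_k}-\eta''(t_k)/P$. So \eqref{block} holds for $t_k\ge T_1$ if $T_1$ is large. On the layer it follows from Step 1 if $\eps$ is small.

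For $k\le n$ put $\Pi_k=\prod_{k<j\le n}(\frac12+g(\theta_j))$, with $\Pi_n=1$. On $\{t_k\ge-1\}$, which contains the support of $\phi_k$, we have
\[
|D\Pi_k|+|D^2\Pi_k|\le Ce^{-T-t_k}\,\Pi_k,\qquad |\phi_k|+|D\phi_k|\le Ce^{t_k}\eta''(t_k).
\]
Hence $L(\Pi_k\phi_k)\le(-c+Ce^{-T})\,\Pi_k\,\eta''(t_k)\le0$ for large $T$. The locally finite sum
\[
w^n=\psi(t_n+2)+\sum_{k\le n}\Pi_k\phi_k
\]
therefore satisfies $Lw^n\le C$, and it vanishes for $z\ge\ell_n+2$.

\emph{Step 3: the lower bound.} Discard from $w^n$ the nonnegative terms containing $\beta h$. We differentiate the rest along the flow of $-Z$, on which all the $\theta_j$ are constant. As long as $t_n<-1$ the derivative is nonnegative. Afterwards, let $k$ be the least index with $t_k\ge-1$. Then the derivative is at least
\[
1+\sum_{k<j\le n}\Pi_j\,\big(g(\theta_j)-\tfrac12\big)-\tfrac12\Pi_k=\tfrac12\Pi_k ,
\]
because $\Pi_j(g(\theta_j)-\frac12)=\Pi_{j-1}-\Pi_j$. Thus $w^n\ge0$ everywhere, and $w^n\ge\Pi_k/2$ whenever $k\le n$ and $z\le\ell_k$. Since $(\frac12+g_+)(\frac12+g_-)\ge2$, the product of the two functions $\Pi_k$ corresponding to the two signs is at least $2^{n-k}$. This gives \eqref{w}.
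\end{proof}

We write $\sigma_\pm$ also for the function $\sum_k\sigma_\pm(t_k,\theta_k,\varphi)$ on $G$. Its supremum is bounded independently of $P$, $T\ge3$ and $\eps$.

\subsection{The second record}

In case (S) it comes from the second root $\chi'$, with $z'=\re\chi'=-\gamma z$ and $\gamma>0$. Apply Lemma \ref{first} also to $\chi'$, with $Z'=-Z/\gamma$, and mark the resulting objects with a prime. Set
\begin{equation}\label{LS}
L^\pm=Z^2+\sigma_\pm Y^2+\gamma^2\sigma'_\pm Y'^2+\eps\Delta .
\end{equation}
Fix $P$ so that the coefficients of $L^\pm$ and of $\gamma^{-2}L^\pm$ are bounded by $P$ for $\eps\le1$. This determines $T_1$ and $T_1'$. Take $T$ large and $T'=\gamma T$, and choose $\ell_0,\ell_0'\ge2$ so that the two families of layers are disjoint. For small $\eps$, Lemma \ref{first} applies to $L^\pm$ for the root $\chi$, and to $\gamma^{-2}L^\pm$ for the root $\chi'$. We put $W^n_\pm=w'^n_\pm$ and $r_n=\ell'_n$.

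In case (P) we use instead the digits of a second homomorphism.

\begin{lemma}\label{second}
Let $\dim\g/\n\ge2$. There are admissible operators $L^\pm$ to which Lemma \ref{first} applies, numbers $K>1$ and $k_0\ge1$, and smooth functions $W^n_\pm\ge0$, $n\ge k_0$, with the following properties. Put $r_k=K^k$, and let $\varrho$ be given by Lemma \ref{depth} for the ellipticity constants of $L^\pm$. Then $L^\pm W^n_\pm\le C$, $W^n_\pm=0$ on $\{\varrho\ge2r_n\}$, and
\begin{equation}\label{W}
\max(W_+^n,W_-^n)\ge c\,(r_n/r_k)^{200}\quad\text{on }\{\varrho\le r_k\},\qquad k_0\le k\le n .
\end{equation}
\end{lemma}

\begin{proof}
There is a nonzero homomorphism $y:G\to\R$ with $y(Z)=0$, and there is $Y'\in\Hor_0$ with $y(Y')=1$. The parameters will be chosen in the order
\[
N,\quad P,\quad T_1,\quad T,\quad \eps,\quad \varrho_0,\quad k_0 ,
\]
and the function $\varrho$ is fixed after $\eps$. We take $K=N^9$.

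\emph{Step 1: a model in the half-plane.} Let $\delta_0=10^{-3}$, $f(\vartheta)=\delta_0\pm\cos\vartheta$ and $q(s)=s+s^{3/2}$. On $(0,2]$ we have $1\le q'\le4$ and $q''=\frac34s^{-1/2}\ge\frac12$. For a constant $p$,
\[
(\partial_s+p\partial_\vartheta)^2e^{N(f-q)}=N\,\Gamma_p\,e^{N(f-q)},\qquad \Gamma_p=N(pf'-q')^2+p^2f''-q''.
\]
For large $N$ the following two facts hold.
\begin{itemize}
\item[(i)] If $s\le N^{-8}$, then $\Gamma_p\le-q''/2$ for all $|p|\le4N$.
\item[(ii)] If $s\le2$ and $f-q\ge-\delta_0$, then $\Gamma_p\le-\frac14$ for some $|p|\le4N$.
\end{itemize}
The first is clear from $q''\ge\frac34N^4$. In the second, $f''\le2\delta_0$. If $|f'|\ge1/N$ we take $p=q'/f'$. Then either $f''\le0$, or $|f'|\ge\frac12$ and $p^2f''\le128\delta_0<\frac14$. If $|f'|<1/N$, then $f''\le-\frac12$, and $p=N$ gives $\Gamma_p\le25N-N^2/2$.

Note that $f-q<-\delta_0$ for $s\ge1$. So there are a finite smooth partition of unity $\pi_i(\vartheta,s)$ on $\R\times[2/K,2]$, periodic in $\vartheta$, and numbers $|p_i|\le4N$, such that
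\[
\sum\pi_i\Gamma_{p_i}\le-\tfrac18\quad\text{where }f-q\ge-\delta_0 .
\]
We can also arrange that only $p_i=0$ is used near $s=2/K$ and near $s=2$.

\emph{Step 2: the operators.} Put $\vartheta_k=y/r_k$ and $s_k=\varrho/r_k$. Define a smooth operator $\mathcal D$ on $G$ by
\[
\mathcal D=\sum_i\pi_i(\vartheta_k,s_k)\,(Z-p_iY')^2\quad\text{on }\{2/K\le s_k\le2\},\quad k\in\mathbb Z .
\]
Take $\ell_0=0$. Let $\pi(z)\in[0,1]$ be smooth and $T$-periodic, equal to $1$ on the layers of Lemma \ref{first}, and supported where $z$ is within distance $1$ of them. We set
\[
L=\pi(z)(Z^2+\sigma Y^2)+(1-\pi(z))\,\mathcal D+\eps\Delta .
\]
Its coefficients satisfy $\eps I\le a$ and $|a|\le P:=CN^2$, and $1\le a(Dz,Dz)\le2$ for small $\eps$. These bounds do not depend on the function $\varrho$, which we take from Lemma \ref{depth} with $\lambda=\eps$, $\Lambda=P$. For large $T$ and small $\eps$, Lemma \ref{first} applies to $L$.

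\emph{Step 3: the blocks.} For $k\le n$ let
\[
E_k=e^{NF_k},\qquad F_k=\sum_{j=k}^nf(\vartheta_j)-q(s_k).
\]
We have $LE_k=NE_k\,(Na(DF_k,DF_k)+LF_k)$, where
\begin{align*}
r_kDF_k&=(f'(\vartheta_k)+O(K^{-1}))\,Dy-q'(s_k)D\varrho,\\
r_k^2LF_k&=(f''(\vartheta_k)+O(K^{-2}))\,a(Dy,Dy)-q''(s_k)\,a(D\varrho,D\varrho)-r_kq'(s_k)L\varrho .
\end{align*}
Recall that $L\varrho>0$. On $\{s_k\le2\}$ we deduce
\begin{equation}\label{crude}
L(\zeta(s_k)E_k)\le C_1N^4r_k^{-2}E_k-Nr_k^{-1}\zeta(s_k)E_kL\varrho ,
\end{equation}
with $C_1$ independent of all the parameters. Call a point \emph{$k$-good} if $s_k\le2/K$, or if $s_k\le2$ and $f(\vartheta_k)-q(s_k)\ge-\delta_0$. At such a point $\zeta(s_k)=1$. We claim that
\begin{equation}\label{fine}
LE_k\le-r_k^{-2}E_k\quad\text{at the $k$-good points where }\pi(z)=0\text{ and }\varrho\ge\varrho_0 .
\end{equation}
Indeed, $(Z-pY')y=-p$, and $(Z-pY')\varrho\to-1$ as $\varrho\to\infty$ by \eqref{b}. Omit the negative term containing $L\varrho$. The contribution of $(Z-p_iY')^2$ to $r_k^2(Na(DF_k,DF_k)+LF_k)$ is then
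\[
\Gamma_{p_i}(\vartheta_k,s_k)+O(N^3/K)+o(1)\,q''(s_k),
\]
where $o(1)$ refers to $\varrho_0\to\infty$. The contribution of $\eps\Delta$ is at most $CN\eps$. So \eqref{fine} follows from (i) if $s_k\le N^{-8}$, and from the choice of the $\pi_i$ otherwise.

\emph{Step 4: a corrector for the layers.} If $T$ is large, there is a smooth $T$-periodic function $\varkappa(z)$ with $\varkappa''\le\frac18$ everywhere and $\varkappa''=-2C_1N^4-1$ on the support of $\pi$. For $k_0\le k\le n$ put
\[
U_k=\zeta(s_k)E_k\,(1+r_k^{-2}\varkappa(z)).
\]
Take $k_0$ so large that $r_k^{-2}|\varkappa|\le\frac14$. Then
\[
LU_k=(1+r_k^{-2}\varkappa)\,L(\zeta(s_k)E_k)+r_k^{-2}\zeta(s_k)E_k\,a(Dz,Dz)\,\varkappa''+O(r_k^{-3}E_k).
\]
For large $k_0$ we obtain
\begin{equation}\label{good}
LU_k\le-\tfrac14r_k^{-2}E_k\quad\text{at all $k$-good points.}
\end{equation}
On the support of $\pi$ this follows from \eqref{crude} and the value of $\varkappa''$. Where $\varrho\le\varrho_0$ it follows from \eqref{crude}, because there $L\varrho\ge c$ and $r_k$ is large. Elsewhere it follows from \eqref{fine}.

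Consider now a point with $s_k\le2$ which is not $k$-good. At each point this happens for at most one $k$. By \eqref{crude} we have $LU_k\le CN^4r_k^{-2}E_k$, with $C$ independent of the parameters. If $k=n$ this is bounded, since $E_n\le1$ there. If $k<n$, the point is $(k+1)$-good and
\[
E_k\le e^{-N\delta_0}e^{Nq(s_{k+1})}E_{k+1}\le e^{1-N\delta_0}E_{k+1}.
\]
For large $N$ we have $CN^4K^2e^{1-N\delta_0}\le\frac14$, and so $L(U_k+U_{k+1})\le0$ by \eqref{good}.

It follows that $W^n=\sum_{k=k_0}^nU_k$ satisfies $LW^n\le C$. It vanishes for $\varrho\ge2r_n$. The two choices of $f$ add up to $2\delta_0$, and $q\le2$ on $(0,1]$. So on $\{\varrho\le r_k\}$
\[
W^n_+W^n_-\ge\tfrac9{16}\,e^{2N\delta_0(n-k)-4N}.
\]
This gives \eqref{W} if $N\delta_0\ge200\log K$, which holds for large $N$.
\end{proof}

\subsection{Proof of Theorem \ref{cex}}

Let $L^\pm$ be given by \eqref{LS} in case (S) and by Lemma \ref{second} in case (P). Let $\varrho$ and $b$ correspond to their common ellipticity constants. For a large $b_0$, let $E^\pm$ be the closed set of points where $b\ge b_0$ and
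\begin{align*}
w^n_\pm&\le b^{16}\quad\text{for all $n$ with }\ell_n<b-b^{1/9},\\
W^n_\pm&\le b^{16}\quad\text{for all $n$ with }r_n<b^{1/4}.
\end{align*}
Here $n$ ranges over the indices for which these functions were defined. We verify the assumptions of Lemma \ref{crit}.

\emph{The sets are disjoint.} Consider a point with $b\ge b_0$. If $\varrho\ge b^{1/8}$, take the largest $n$ with $\ell_n<b-b^{1/9}$. Then $\ell_n-z\ge b^{1/8}/2$, and \eqref{w} gives $\max(w^n_+,w^n_-)>b^{16}$. If $\varrho<b^{1/8}$, take the largest $n$ with $r_n<b^{1/4}$. In case (S) we have $z>0$, so $z'<0$, and \eqref{w} for the second root gives $\max(W^n_+,W^n_-)\ge ce^{cr_n}>b^{16}$. In case (P) we use \eqref{W} with the least $k$ such that $r_k\ge b^{1/8}$. It gives $\max(W^n_+,W^n_-)\ge cb^{25}>b^{16}$.

\emph{The diffusions end up in them.} Let $x_t$ be the diffusion of $L=L^\pm$ started at $e$; from now on $t$ denotes time. The process $z(x_t)$ is a martingale whose quadratic variation is comparable to $t$. Write $z^*_t=\max_{s\le t}z(x_s)$. By a time change to Brownian motion, almost surely for all large $t$
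\begin{equation}\label{range}
t^{1/3}\le z^*_t\le t/2,\qquad \min_{s\le t}z(x_s)\le-t^{1/3}.
\end{equation}

Let $\tau_j$ be the first time when $z(x_t)=j$. By \eqref{expb}, $e^{-\delta b}$ is a positive supermartingale along $x_t$. In particular $b(x_t)$ is almost surely bounded below. Again by \eqref{expb}, $e^{\delta b}+C(e^{\delta j}-e^{\delta z})$ is a positive supermartingale up to time $\tau_j$ if $C$ is large. Since $b(x_{\tau_j})\ge j$, the maximal inequality gives
\[
\mathbb P\Big(\inf_{t\ge\tau_j}b(x_t)\le j-\log^2j\Big)+\mathbb P\Big(\sup_{t\le\tau_j}b(x_t)\ge j+\log^2j\Big)\le Ce^{-\delta\log^2j}.
\]
By the Borel--Cantelli lemma and \eqref{range}, almost surely for all large $t$
\begin{equation}\label{clock}
|b(x_t)-z_t^*|\le2\log^2t,\qquad t^{1/3}/2\le b(x_t)\le t,\qquad \max_{s\le t}\varrho(x_s)\ge t^{1/3}/2 .
\end{equation}

Now let $v^n$ denote either $w^n_\pm$ or $W^n_\pm$, and let $\tau^n$ be the first time when $v^n(x_t)=0$. Since $v^n\ge0$ and $Lv^n\le C$, for $j\ge0$
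\[
\mathbb P\Big(\sup_{\tau^n\le t\le\tau^n+2^j}v^n(x_t)\ge n^24^j\Big)\le Cn^{-2}2^{-j}.
\]
These probabilities are summable in $n$ and $j$. So there is an almost surely finite random constant $C_*$ such that
\begin{equation}\label{polybound}
v^n(x_t)\le C_*n^2(1+t)^2\quad\text{for all $n$ and all }t\ge\tau^n .
\end{equation}

Let $t$ be large and write $b=b(x_t)$. If $\ell_n<b-b^{1/9}$, then $\ell_n+2\le z_t^*$ by \eqref{clock}, so $w^n_\pm$ has already vanished along the path. If $r_n<b^{1/4}\le t^{1/4}$, the same is true for $W^n_\pm$. Indeed, by \eqref{range} and \eqref{clock}, the function $z'$ in case (S), or $\varrho$ in case (P), has already exceeded $2r_n$. All these indices satisfy $n\le Ct$. So \eqref{polybound} and \eqref{clock} give $v^n(x_t)\le CC_*t^4\le b^{16}$. Thus $x_t\in E^\pm$ for all large $t$, and Lemma \ref{crit} concludes the proof. \qed

\section{Conclusion, examples and sharpness}\label{final}

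\subsection{Proofs of the main theorems}

Suppose first that $G=(\R^d,\circ)$ is not solvable. It has no nontrivial compact subgroup, so its Levi factor is noncompact and $G$ is not amenable. Then $\Delta$ has a bounded nonconstant harmonic function \cite{Az}. So all the properties in Theorems \ref{main1} and \ref{main2} fail, and we may assume that $G$ is solvable.

In case (R), write the root as $i\varphi$ and take $Z\in\Hor$ with $\varphi(Z)=1$. The map $\alpha$ of Lemma \ref{cocycle} does not vanish on $\Hor\cap\ker\varphi$. After multiplying $\xi$ by a constant, Proposition \ref{rot} applies.

\begin{proof}[Proof of Theorem \ref{main1}]
Clearly (a) implies (b). Propositions \ref{nil} and \ref{hei} show that (c) implies (a). If (c) fails, Lemma \ref{cases} leaves the cases (R), (S), (P). Then (b) fails by Proposition \ref{rot} or by Theorem \ref{cex}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
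The nilpotent case is Proposition \ref{nil}. Otherwise there is a nonzero root. If it is purely imaginary we use Proposition \ref{rot}, which allows any $\lambda<\Lambda$. If not, we use Proposition \ref{expo}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
The first statement is Proposition \ref{poly}. If the growth is not polynomial, some $\ad X$ has an eigenvalue with nonzero real part \cite{Gu}. Then some root has nonzero real part, and Proposition \ref{expo} applies.
\end{proof}

\subsection{Examples and comparison with the literature}

The table shows which Liouville properties hold on the basic examples, for any choice of $\X$. Here Aff is the affine group of the line, and Sol is $\R\ltimes\R^2$ with the action $\mathrm{diag}(e^z,e^{-z})$.

\begin{center}
\begin{tabular}{l|cccc}
 & bounded & one-sided & \eqref{super} with & bounded solutions\\
 & solutions & solutions & large $\Lambda/\lambda$ & of $\Delta u=0$\\ \hline
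nilpotent groups & yes & yes & yes & yes\\
roto-translations & no & no & yes & yes\\
Aff, Heintze groups & yes & no & no & yes\\
Sol, $\mathrm{Aff}\times\R$ & no & no & no & yes
\end{tabular}
\end{center}

\begin{rem}
The group of Example \ref{rt} has polynomial growth. So it satisfies the doubling property and the Poincar\'e inequality at all scales, and its sub-Laplacian satisfies a scale-invariant Harnack inequality \cite{VSC}. By Proposition \ref{rot}, such an inequality fails in non-divergence form, even for smooth coefficients arbitrarily close to the identity. Thus Theorem \ref{harnack} cannot be extended to large scales under these geometric assumptions.
\end{rem}

\begin{rem}
On $\R^d$, on the Heisenberg group and on groups of H-type, the condition $Q_\infty\le\Lambda/\lambda+1$ of Theorem \ref{main3} is that of \cite{CL}, \cite{CT} and \cite{BG2}, respectively. It is sharp in the first two cases \cite{CL,BG1}. We do not claim that it is sharp on every group.
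\end{rem}

\begin{rem}
The operators of Theorem \ref{cex} have a large ellipticity ratio, unlike those of Proposition \ref{rot}. We have not determined the smallest ratio for which bounded nonconstant solutions exist in the cases (S) and (P). The classification also leaves out the Lie groups that contain nontrivial compact subgroups.
\end{rem}

\end{document}
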